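\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_2}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_2}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{f}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\rb}{\overline{r}}
\newcommand{\rhob}{\overline{\rho}}
\newcommand{\sigt}{\widetilde{\sigma}}
\newcommand{\Wcr}{W^{\mathrm{cr}}}
\newcommand{\Rloc}{R^{\mathrm{loc}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ad}{ad}
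\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Nrd}{Nrd}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{con}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}

\title{The weight part of Serre's conjecture for $\GL_2$ at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the weight part of Serre's conjecture for two-dimensional mod $2$ Galois representations of totally real fields with non-solvable image. The prime $2$ may be arbitrarily ramified, and nothing is assumed about the representation at the places above $2$.

The proof uses modularity lifting only for potentially Barsotti--Tate representations of supercuspidal type, where Kisin's $2$-adic theorem applies. The irreducible components of the Emerton--Gee stack take the place of the change of weight theorems which are used at odd primes.
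\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Overview}
The weight part of Serre's conjecture \cite{Ser87} says that the weights in which a modular mod $p$ Galois representation occurs can be read off from its restrictions to the decomposition groups at $p$. The smallest example is that of an irreducible $\rhob:G_\QQ\to\GL_2(\Fb)$. Here there are just two weights, the trivial and the standard representation of $\GL_2(\FF_2)$, corresponding to modular forms of weights $2$ and $3$. The second always occurs. The first occurs unless $\rhob|_{G_{\QQ_2}}$ is \emph{tr\`es ramifi\'e}, that is, unless
$$
\rhob|_{G_{\QQ_2}}\cong\chi\otimes\begin{pmatrix}1&c\\0&1\end{pmatrix}
$$
for a class $c\in H^1(G_{\QQ_2},\Fb)=\QQ_2^\times\otimes\Fb$ of non-zero valuation.

Over a totally real field $F$ there are many more weights, and the answer depends on the local extension classes in a finer way. A recipe was proposed by Buzzard--Diamond--Jarvis \cite{BDJ10} when $p$ is unramified in $F$, and was extended to all $F$ in \cite{Sch08,Gee11a,BLGG13}. For $p>2$ it is a theorem, under the Taylor--Wiles hypothesis, by \cite{BLGG13,GK14,New14,GLS14,GLS15}. The prime $p=2$ has remained open. The purpose of this paper is to treat it.

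\subsection*{Our main result}
For a representation $\rb:G_K\to\GL_2(\Fb)$ of a $2$-adic field let $\Wcr(\rb)$ be the set of Serre weights predicted by the crystalline lifts of $\rb$ (Definition~\ref{def-Wcr}). Modularity of a given weight for a given quaternion algebra is recalled in Definition~\ref{def-modular}.

\begin{thm}\label{main}
Let $F$ be a totally real field, and let $D$ be a quaternion division algebra over $F$ which is split at the places above $2$ and at no more than one infinite place. Let $\rhob:G_F\to\GL_2(\Fb)$ be continuous with non-solvable image, and suppose that $\rhob$ is modular for $D$ of some weight. Then $\rhob$ is modular for $D$ of weight $\bigotimes_{v\mid2}\sigma_v$ if and only if
$$
\sigma_v\in\Wcr(\rhob|_{G_{F_v}})\qquad\text{for every }v\mid 2 .
$$
\end{thm}

By \cite[Theorem 5.4]{Wan22} the set $\Wcr$ agrees with the explicit set of weights of \cite{BLGG13}, which is that of \cite{BDJ10} when $2$ is unramified. Thus Theorem~\ref{main} proves the Buzzard--Diamond--Jarvis conjecture and its ramified generalisation for mod $2$ representations with non-solvable image. Non-solvability is the usual Taylor--Wiles hypothesis at $2$. The irreducible representations which it excludes are the dihedral ones, and we prove nothing about these.

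\subsection*{Relation to earlier work}
The closest result is due to Wang \cite{Wan22}. He extended the local results of \cite{GLS14,GLS15} to $p=2$ and deduced that, for unitary groups of rank two, every modular weight is a predicted weight. He left the converse open, and pointed out the obstacle. For odd $p$ the predicted weights are produced by the change of weight theorems of \cite{BLGGT14}, which exclude $p=2$. Kisin's $2$-adic lifting theorem \cite{Kis09b} is not an immediate substitute, because it allows potentially ordinary representations only at places where $F_v=\QQ_2$. When $2$ splits completely in $F$ much stronger lifting theorems are known \cite{Pas16,Tun21}, but these rely on the $2$-adic Langlands correspondence for $\GL_2(\QQ_2)$.

Several of the ideas below come from elsewhere. Lifts of prescribed type were used to produce weights by Gee \cite{Gee11b}, supports of patched modules by Gee--Kisin \cite{GK14}, and cuspidal types, as a way of forcing non-ordinarity, by Kisin \cite{Kis09a}. The $2$-adic patching argument and the method for producing lifts are those of Khare--Wintenberger \cite{KW09b}. For odd $p$, Caraiani--Emerton--Gee--Savitt \cite{CEGS25} showed, using \cite{GK14}, that the weights of $\rb$ are governed by the components of the Emerton--Gee stack on which $\rb$ lies; we argue from the components to the weights. Finally, Emerton--Gee--Pan--Zhu \cite{EGPZ26} recently used this stack to compare special fibres of local deformation rings, and so constructed global lifts on prescribed components, including for $p=2$. Their theorem contains the existence of the Galois representation in Proposition~\ref{prop-components}, though we include a proof of the case that we need.

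\subsection*{Method of proof}
To a representation $V$ of $\prod_{v\mid2}\GL_2(\cO_{F_v})$ we attach a closed subset $Z(V)$ of the product of the local deformation spaces of $\rhob$. Roughly, it is the closure of the locus seen by modular forms with coefficients in $V$ and of any odd level. For a Serre weight $\sigma$ we must decide when $Z(\sigma)$ is non-empty. There are four steps.

\subsubsection*{Step 1} If $\sigma$ is not a twist of the Steinberg representation, then the representations having a crystalline lift of weight $\sigma$ form a single irreducible component of the Emerton--Gee stack, and this component determines $\sigma$. We deduce this from \cite{GLS15,Wan22} by counting extension classes.

\subsubsection*{Step 2} We show that $Z(\sigma)$ lies in the crystalline locus of weight $\sigma$. The difficulty is that $\sigma$ need not lift to a paritious weight. We pass to the adjoint representation, which loses a twist by a character. In characteristic $2$ this twist can be recovered from the determinant.

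\subsubsection*{Step 3} Every weight $\sigma$ occurs in the reduction $\overline\lambda$ of some supercuspidal type $\lambda$. No representation of such a type is potentially ordinary, so Kisin's theorem applies to all of them. It follows that $Z(\overline\lambda)$ fills out the whole special fibre of the deformation space of type $\lambda$ at the places above $2$. Now $Z(\overline\lambda)$ is the union of the $Z(\sigma')$ for the constituents $\sigma'$ of $\overline\lambda$, and by the first two steps a branch of the component attached to $\sigma$ can only be accounted for by $\sigma'=\sigma$.

\subsubsection*{Step 4} It remains to see that the special fibre of type $\lambda$ does contain the component attached to $\sigma$. Since that component is irreducible, this can be checked near any one of its points. We check it by patching a second global representation, which is modular of weight $\sigma$ by construction.

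The Steinberg weights need a short separate argument, using Kummer theory locally and oldforms globally.

\subsection*{Conventions}
We write $\cO$ for the integers in a finite extension of $\QQ_2$, with uniformiser $\varpi$ and residue field $\FF$. We enlarge $\cO$ whenever convenient. In particular, the irreducible components that we consider are geometrically irreducible. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$; note that it is trivial modulo $2$. Frobenius elements are arithmetic and correspond to uniformisers under class field theory. We fix an isomorphism $\Qb\cong\mathbb{C}$.

\section{Serre weights}

In the next three sections $K/\QQ_2$ is a finite extension with residue field $k$, residue degree $f$ and ramification degree $e$. For $\tau:k\to\Fb$ let $\omega_\tau:I_K\to\Fb^\times$ be the corresponding fundamental character. Note that $\prod_\tau\omega_\tau=1$.

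\begin{defn}
The irreducible $\Fb$-representations of $\GL_2(k)$ are called \emph{Serre weights}. They are the representations
$$
\sigma_{a,b}=\bigotimes_{\tau}\left({\det}^{b_\tau}\otimes\Sym^{a_\tau-b_\tau}k^2\right)\otimes_{k,\tau}\Fb
$$
with $b_\tau,a_\tau-b_\tau\in\{0,1\}$ and some $b_\tau=0$. We call $\sigma=\sigma_{a,b}$ \emph{Steinberg} if $a_\tau-b_\tau=1$ for every $\tau$. In this case we put $\sigma^\flat=\sigma_{b,b}$, so that $\sigma$ is the twist of the Steinberg representation by the character $\sigma^\flat$. For any $\sigma$ set
$$
\alpha_\sigma=\prod_\tau\omega_\tau^{a_\tau},\qquad\beta_\sigma=\prod_\tau\omega_\tau^{b_\tau}.
$$
A non-Steinberg weight is determined by the pair $(\alpha_\sigma,\beta_\sigma)$.
\end{defn}

\begin{defn}\label{def-Wcr}
A \emph{lift} $\sigt$ of $\sigma_{a,b}$ is a choice, for each $\tau$, of one embedding $\kappa:K\to\Qb$ above $\tau$. Put $(a_\kappa,b_\kappa)=(a_\tau,b_\tau)$ for the chosen embeddings and $(a_\kappa,b_\kappa)=(0,0)$ for the others. A crystalline representation has \emph{type $\sigt$} if its $\kappa$-Hodge--Tate weights are $\{a_\kappa+1,b_\kappa\}$ for all $\kappa$. For $\rb:G_K\to\GL_2(\Fb)$ we let $\Wcr(\rb)$ be the set of $\sigma$ such that $\rb$ has a crystalline lift of type $\sigt$ for some $\sigt$.
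\end{defn}

If $\sigma\in\Wcr(\rb)$ then the central character of $\sigma$ is the inverse of $\det\rb|_{\cO_K^\times}$. As $k^\times$ has odd order, it follows that $\Wcr(\rb)$ contains at most one Steinberg weight. As usual, \emph{Barsotti--Tate} means crystalline with Hodge--Tate weights $\{0,1\}$ at every embedding.

\begin{defn}
We say that $\rb$ is \emph{tr\`es ramifi\'e} if $\rb\cong\chi\otimes\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$, where $\chi$ is a character and the class $c\in H^1(G_K,\Fb)=K^\times\otimes\Fb$ does not lie in $\cO_K^\times\otimes\Fb$.
\end{defn}

\begin{lem}\label{lem-fontaine}
No lift of a tr\`es ramifi\'e representation becomes Barsotti--Tate over a tamely ramified extension of $K$.
\end{lem}
\begin{proof}
A tame extension has odd ramification degree, so $\rb$ stays tr\`es ramifi\'e over it. We can therefore suppose that the lift is Barsotti--Tate over $K$. It then comes from a $2$-divisible group \cite[2.2.6]{Kis06}, so the upper ramification breaks of $\rb$ are at most $2e-1$ by \cite[Th\'eor\`eme A]{Fon85}. But the field cut out by $\rb$ contains the square root of an element of odd valuation, and this gives a break at $2e$.
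\end{proof}

Choose a uniformiser $\pi$ as in \cite[Lemma 2.1]{Wan22} and a compatible system of $2$-power roots of it, and set $K_\infty=K(\pi^{1/2^\infty})$.

\begin{lem}\label{lem-restriction}
For $\chi:G_K\to\Fb^\times$, the image of $H^1(G_K,\chi)\to H^1(G_{K_\infty},\chi)$ has dimension $ef$ if $\chi\neq1$ and $ef+1$ if $\chi=1$.
\end{lem}
\begin{proof}
The source has dimension $ef$ or $ef+2$ respectively. Let $L/K$ be the extension cut out by $\chi$, which has odd degree. Then $L_n=L(\pi^{1/2^n})$ is totally ramified of degree $2^n$ over $L$, and $\pi^{1/2^n}$ has odd valuation in $L_n$. If $x\in L^\times$ is a square in $L_{n+1}$ but not in $L_n$, then $x\pi^{1/2^n}$ is a square in $L_n$, and taking valuations gives $n=0$. So the kernel of $H^1(G_L,\Fb)\to H^1(G_{LK_\infty},\Fb)$ is the line spanned by the Kummer class of $\pi$. This line is fixed by $\Gal(L/K)$, while $H^1(G_K,\chi)$ is the $\chi^{-1}$-eigenspace in $H^1(G_L,\Fb)$.
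\end{proof}

The next result concerns the Breuil--Kisin module of a crystalline lift. With the contravariant conventions of \cite{GLS15}, its reduction $\mathfrak{M}$ is a free $k[[u]]\otimes\Fb$-module with a Frobenius, from which $\rb|_{G_{K_\infty}}$ is recovered by an exact linear functor.

\begin{thm}[Gee--Liu--Savitt, Wang]\label{thm-gls}
Suppose that $\rb$ is reducible and has a crystalline lift of type $\sigt$, with $\sigma=\sigma_{a,0}$. Then $\mathfrak{M}$ has a basis in which the $\tau$-part of Frobenius is
$$
\begin{pmatrix}c_\tau u^{t_\tau}&y_\tau\\0&c'_\tau u^{s_\tau}\end{pmatrix},\qquad s_\tau,t_\tau\geq0,\quad s_\tau+t_\tau=a_\tau+e,\quad\max(s_\tau,t_\tau)>a_\tau,
$$
and the following hold.
\begin{enumerate}
\item The corresponding filtration of $\rb|_{G_{K_\infty}}$ has subcharacter $\chi_1$ and quotient $\chi_2$, where $\chi_1,\chi_2$ are characters of $G_K$ with $\chi_1|_{I_K}=\prod\omega_\tau^{s_\tau}$ and $\chi_2|_{I_K}=\prod\omega_\tau^{t_\tau}$. The constants $c_\tau,c'_\tau\in\Fb^\times$ depend only on $s,t,\chi_1,\chi_2$.
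\item Each $y_\tau$ is a polynomial of degree less than $s_\tau$, and if $t_\tau\leq a_\tau$ then its non-zero terms have degrees in $\{t_\tau\}\cup[a_\tau+1,s_\tau-1]$. The only exception is that when $\chi_1=\chi_2$ one fixed $y_\tau$ may have one further term, in a degree depending only on $s$ and $t$.
\end{enumerate}
\end{thm}
\begin{proof}
For odd $p$ this is \cite[3.1.2 and 5.1.5]{GLS15}. It is extended to $p=2$ in \cite[\S5]{Wan22}.
\end{proof}

\begin{cor}\label{cor-allextensions}
Let $\chi_1,\chi_2:G_K\to\Fb^\times$ be characters, and suppose that every representation $\left(\begin{smallmatrix}\chi_1&*\\0&\chi_2\end{smallmatrix}\right)$ has a crystalline lift of type $\sigt$. Then $\chi_1|_{I_K}=\alpha_\sigma$ and $\chi_2|_{I_K}=\beta_\sigma$. If moreover $\chi_1=\chi_2$, then $\sigma$ is Steinberg.
\end{cor}
\begin{proof}
After twisting by a crystalline character we can assume $b=0$. Put $\chi=\chi_1/\chi_2$. For fixed $(s,t)$ the class of the extension in Theorem~\ref{thm-gls} depends linearly on $(y_\tau)$, so these classes form a subspace $E_{s,t}\subset H^1(G_{K_\infty},\chi)$. Leaving aside the exceptional term, the number of coefficients allowed in $y_\tau$ is $e-t_\tau$ if $t_\tau\leq a_\tau$, and is $s_\tau\leq e-1$ otherwise. By Lemma~\ref{lem-restriction}, $E_{s,t}$ therefore has smaller dimension than the image of $H^1(G_K,\chi)$ unless $t=0$.

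A non-split extension has only one stable line, so by hypothesis every non-zero class in this image lies in one of the finitely many $E_{s,t}$. Since $\Fb$ is infinite, the case $t=0$ must occur. Hence $\chi_2$ is unramified and $\chi_1|_{I_K}=\prod\omega_\tau^{a_\tau+e}=\alpha_\sigma$. If $\chi_1=\chi_2$ then $\alpha_\sigma=1$, so $\sigma$ is trivial or Steinberg. The trivial weight is excluded by Lemma~\ref{lem-fontaine}.
\end{proof}

\section{Crystalline loci in the Emerton--Gee stack}

Let $\cX$ be the underlying reduced stack of the moduli stack of rank two \'etale $(\varphi,\Gamma)$-modules for $K$, viewed over $\Fb$. It is an algebraic stack of finite type whose $\Fb$-points are the representations $G_K\to\GL_2(\Fb)$. Given characters $\alpha,\beta:I_K\to\Fb^\times$ which extend to $G_K$, we define:
\begin{itemize}
\item $\cX(\alpha,\beta)$, the closure of the set of all $\left(\begin{smallmatrix}\chi_1&*\\0&\chi_2\end{smallmatrix}\right)$ with $\chi_1|_{I_K}=\alpha$, $\chi_2|_{I_K}=\beta$ and $\chi_1\neq\chi_2$;
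\item $\cX^{\St}(\beta)$, the closure of the set of all $\left(\begin{smallmatrix}\chi&*\\0&\chi\end{smallmatrix}\right)$ with $\chi|_{I_K}=\beta$.
\end{itemize}
By a \emph{Galois type} $\bt$ we mean an inertial type together with two distinct Hodge--Tate weights at each embedding. We view $\sigt$ as a Galois type with trivial inertial type. For $\rb:G_K\to\GL_2(\FF)$ let $R^\square$ be the universal lifting ring, and let $R^{\bt}$ be its reduced $\cO$-flat quotient classifying potentially crystalline lifts of type $\bt$. If $R^\bt$ is non-zero then it is equidimensional of dimension $5+ef$ and has regular generic fibre \cite[3.3.8]{Kis08}.

\begin{thm}[Emerton--Gee]\label{thm-eg}\hfill
\begin{enumerate}
\item The $\cX(\alpha,\beta)$ and $\cX^{\St}(\beta)$ are the distinct irreducible components of $\cX$. They have dimension $ef$.
\item The representations with a potentially crystalline lift of type $\bt$ are the $\Fb$-points of a union $\cZ(\bt)$ of irreducible components of $\cX$. The same is true of the representations with a potentially semistable lift of type $\bt$.
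\item Up to nilpotents, $\cZ(\bt)$ pulls back to the quotient $R^\bt/\varpi$ of the versal ring $R^\square$. A closed substack of $\cX$ of dimension $n$ pulls back to a quotient of dimension at most $n+4$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is the two-dimensional case of \cite[\S5.5 and 6.5.1]{EG23}, where the components are constructed as closures of irreducible families of extensions. These families are the ones above because $\varepsilon$ is trivial modulo $2$. For (2) and (3) see \cite[4.8.10, 4.8.12, 4.8.14]{EG23} and the proof of the last of these. All of these results allow $p=2$.
\end{proof}

\begin{prop}\label{prop-loci}
If $\sigma$ is not Steinberg then $\cZ(\sigt)=\cX(\alpha_\sigma,\beta_\sigma)$. If $\sigma$ is Steinberg then $\cZ(\sigt)\subset\cX(\beta_\sigma,\beta_\sigma)\cup\cX^{\St}(\beta_\sigma)$.
\end{prop}
\begin{proof}
There is a sum of two crystalline characters of type $\sigt$, so $\cZ(\sigt)$ is a non-empty union of components. Corollary~\ref{cor-allextensions} rules out all the components other than those listed.
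\end{proof}

\begin{prop}\label{prop-steinberg}\hfill
\begin{enumerate}
\item If $\rb$ is tr\`es ramifi\'e then every element of $\Wcr(\rb)$ is Steinberg.
\item If $\rb$ is not tr\`es ramifi\'e and $\sigma\in\Wcr(\rb)$ is Steinberg, then $\sigma^\flat\in\Wcr(\rb)$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $[\,\cdot\,]$ for Teichm\"uller lifts. If $\chi_1\neq\chi_2$ then $H^2(G_K,\chi_1/\chi_2)=0$, so any $\left(\begin{smallmatrix}\chi_1&*\\0&\chi_2\end{smallmatrix}\right)$ has a lift $\left(\begin{smallmatrix}\varepsilon[\chi_1]&*\\0&[\chi_2]\end{smallmatrix}\right)$. Over the tame extension cut out by $\chi_1$ and $\chi_2$ this lift is given by a Kummer class lying in a non-trivial eigenspace for the Galois group. The class thus has valuation zero, and so the lift becomes Barsotti--Tate. By Theorem~\ref{thm-eg}(2), every point of $\cX(\alpha,\beta)$ then has a lift which becomes Barsotti--Tate over a tame extension. Part (1) now follows from Lemma~\ref{lem-fontaine} and Proposition~\ref{prop-loci}.

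For (2) we twist so that $\sigma^\flat$ is trivial. By Proposition~\ref{prop-loci} we can assume $\rb\in\cX^{\St}(1)$. By Kummer theory, each member of the family defining $\cX^{\St}(1)$ has a semistable lift with Hodge--Tate weights $\{0,1\}$. Hence so does $\rb$. If this lift is crystalline we are done. Otherwise it is an unramified twist of an extension of $1$ by $\varepsilon$, so $\rb$ is an unramified twist of some $\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$. By assumption $c\in\cO_K^\times\otimes\Fb$, and lifting $c$ to a Kummer class of units gives a Barsotti--Tate lift.
\end{proof}

We will use these results in terms of lifting rings with fixed determinant. Fix $\rb$, and let $\psi$ be the Teichm\"uller lift of $\det\rb$. Write $Y(\bt)$ for the closed subset of $\Spec R^\bt/\varpi$ on which the determinant equals $\det\rb$, and $R^{\bt,\psi}$ for the quotient of $R^\bt$ on which the determinant equals $\psi\varepsilon$.

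\begin{lem}\label{lem-local}\hfill
\begin{enumerate}
\item If $\rb\in\cZ(\bt)$ then $Y(\bt)$ is equidimensional of dimension $3+ef$. Otherwise it is empty.
\item If $\cZ(\bt)\subset\cZ(\bt')$ then $Y(\bt)\subset Y(\bt')$.
\item If $Y(\bt)\cap Y(\bt')$ has dimension $3+ef$ then $\cZ(\bt)$ and $\cZ(\bt')$ have a common irreducible component.
\item Suppose that $\rb\in\cZ(\bt)$ and that lifts of type $\bt$ have determinant $\psi\varepsilon$ on $I_K$. Then $R^{\bt,\psi}$ is $\cO$-flat and equidimensional of dimension $4+ef$, with regular generic fibre and with special fibre $Y(\bt)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $A$ be $R^\bt/\varpi$, or $(R^\bt\otimes_{R^\square}R^{\bt'})/\varpi$, or the ring $R^\bt$ in (4). Over $A$ the determinant is $\psi\varepsilon$ times an unramified character, which sends Frobenius to $1+y$, say. The lifts classified by $A$ are stable under unramified twists. Twisting by the unramified character with value $1+x$ therefore gives an isomorphism
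\begin{equation}\label{eq-twist}
A\otimes_{\cO[[y]]}\cO[[x]]\cong(A/y)[[x]],\qquad 1+y=(1+x)^2 .
\end{equation}
The left hand side is free of rank two over $A$, and is \'etale over $A$ after inverting $2$. In particular $\dim A/y=\dim A-1$. All four statements now follow from Theorem~\ref{thm-eg} and the properties of $R^\bt$ recalled before it.
\end{proof}

\section{Supercuspidal types}

In this section $\psi$ is a character of $\cO_K^\times$ of odd order.

\begin{defn}
A \emph{supercuspidal type} is a smooth representation $\lambda$ of $\GL_2(\cO_K)$ on a finite free $\cO$-module, with central character $\psi^{-1}$, such that the irreducible smooth representations $\Pi$ of $\GL_2(K)$ with $(\Pi\otimes\lambda)^{\GL_2(\cO_K)}\neq0$ are exactly the unramified twists of one supercuspidal representation.
\end{defn}

These $\Pi$ are characterised by the restriction to inertia of their Langlands parameters. We write $\bt(\lambda)$ for the Galois type given by this inertial type and the Hodge--Tate weights $\{0,1\}$, normalised to agree with local-global compatibility for the representations $\rho_\Pi$ of the next section. A Galois representation of type $\bt(\lambda)$ has determinant $\psi\varepsilon$ on inertia. It is not potentially ordinary, since otherwise the slope zero part of its potentially crystalline module would be a line in an irreducible Weil--Deligne representation. If $\psi$ is trivial and $\lambda=\cO$ is the trivial representation, we let $\bt(\lambda)$ be the Barsotti--Tate type.

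\begin{lem}\label{lem-types}\hfill
\begin{enumerate}
\item There is a supercuspidal type whose reduction has, as constituents, all the Serre weights with central character $\overline\psi{}^{-1}$.
\item Each non-Steinberg weight with this central character is a constituent of the reduction of a supercuspidal type which has no Steinberg constituent.
\end{enumerate}
\end{lem}
\begin{proof}
Let $I_1$ be the pro-$2$ Iwahori subgroup, and define a character $\theta$ of $\cO_K^\times I_1$ by
$$
\theta\left(z\begin{pmatrix}a&b\\\pi c&d\end{pmatrix}\right)=\psi(z)^{-1}(-1)^{\operatorname{Tr}_{k/\FF_2}(b+c)} .
$$
The irreducible representations containing $\theta^{-1}$ are the simple supercuspidals compactly induced from its extensions to the group generated by $\cO_K^\times I_1$ and $\left(\begin{smallmatrix}0&1\\\pi&0\end{smallmatrix}\right)$; see \cite[\S15]{BH06}. They form one orbit under unramified twists, so $\lambda=\operatorname{Ind}_{\cO_K^\times I_1}^{\GL_2(\cO_K)}\theta$ is a supercuspidal type. Since $\theta$ is trivial on $I_1$ modulo $\varpi$, and every Serre weight has a non-zero $I_1$-fixed vector, (1) follows from Frobenius reciprocity.

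For (2) let $P$ be the projective envelope of $\sigma$ over $\cO[\GL_2(k)]$. Its character vanishes on a non-trivial unipotent element. On such an element the one-dimensional and principal series characters take the value $1$, the twists of the Steinberg character take the value $0$, and the cuspidal characters take the value $-1$. By Brauer reciprocity the characters occurring in $P$ are those whose reduction contains $\sigma$. This excludes the twists of the Steinberg character, so some cuspidal character occurs. A lattice in it is a supercuspidal type \cite[\S11]{BH06}. Its rank is $|k|-1$, whereas a Steinberg weight has dimension $|k|$.
\end{proof}

\section{Quaternionic modular forms}\label{sec-forms}

Let $F$ and $D$ be as in Theorem~\ref{main}, and let $\rhob:G_F\to\GL_2(\FF)$ have non-solvable image. By Dickson's classification the projective image of $\rhob$ is conjugate to the simple group $\SL_2(\FF_{2^r})$ for some $r\geq2$. Let $\psi$ be the Teichm\"uller lift of $\det\rhob$. It has odd order, so we can view it as a character of $\Af^\times/F^\times$, where $\Af$ denotes the finite ad\`eles of $F$.

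Let $i\in\{0,1\}$ be the number of infinite places at which $D$ splits, and let $\mathcal{H}$ be a point or $\mathbb{C}\setminus\mathbb{R}$ accordingly. A \emph{level} is a compact open subgroup $U=\prod_wU_w$ of $(D\otimes\Af)^\times$ whose part above $2$ is $U_2=\prod_{v\mid2}\GL_2(\cO_{F_v})$, and such that some $U_w$ has torsion-free image in $D_w^\times/F_w^\times$. Set
$$
X_U=D^\times\backslash\big((D\otimes\Af)^\times\times\mathcal{H}\big)/U .
$$
Let $V$ be a continuous representation of $U_2$ on a finite $\cO$-module, with a central character of finite order. By Chevalley's theorem on units we can shrink $U$ away from $2$ so that $F^\times\cap U$ acts trivially on $V$, and we always do so. Then $V$ defines a local system on $X_U$, whose sections satisfy $\phi(gu)=u^{-1}\phi(g)$. Write $q_w$ for the order of the residue field $k_w$. Let $\fm$ be the maximal ideal of the Hecke algebra at the good places $w$ for which $X^2-T_wX+q_wS_w$ reduces to the characteristic polynomial of $\rhob(\Frob_w)$, and put
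$$
H(U,V)=H^i(X_U,V)_\fm .
$$

\begin{defn}\label{def-modular}
For a Serre weight $\sigma=\bigotimes_{v\mid2}\sigma_v$, we say that $\rhob$ is \emph{modular for $D$ of weight $\sigma$} if $H(U,\sigma)\neq0$ for some level $U$.
\end{defn}

We recall some standard facts. When $i=1$ the groups $H^0$ and $H^2$ are built from functions factoring through the reduced norm, on which $T_w$ is divisible by $1+q_w$. As $\tr\rhob\neq0$, they vanish after localising at $\fm$. So in both cases $H(U,-)$ is exact and preserves torsion-freeness, and shrinking $U$ gives injections. The Hecke algebra acting faithfully on $H(U,V)$ carries a deformation of $\rhob$ in which $\Frob_w$ has characteristic polynomial $X^2-T_wX+q_wS_w$. Indeed, working modulo $\varpi^n$ and shrinking the level above $2$ reduces this to trivial coefficients.

By a \emph{coefficient module} we mean a smooth $V$ as above with central character $\psi^{-1}$. For these we take $U$ small enough that $\psi$ is trivial on $U_w\cap F_w^\times$ for $w\nmid2$, and we let
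$$
M(U,V)\subset H(U,V)
$$
be the submodule on which $\Af^\times$ acts by $\psi$. Our condition on levels ensures that $\Af^\times/F^\times(U\cap\Af^\times)$ acts freely on $X_U$. By Hochschild--Serre, $M(U,V)$ is the localised cohomology of a local system on $X_U/\Af^\times$. This is again concentrated in degree $i$, so $M(U,-)$ is exact. If $H(U,\sigma)\neq0$ then it contains an eigenvector for $\Af^\times$, necessarily with character $\overline\psi$. Thus $\sigma$ is a coefficient module and $M(U,\sigma)\neq0$.

Write $\TT(U,V)$ for the Hecke algebra acting faithfully on $M(U,V)$. If $V$ is torsion-free then $M(U,V)\otimes\Qb$ is a sum of copies of the spaces $(\Pi_{\mathrm f}\otimes V)^U$, where $\Pi$ runs over the automorphic representations of parallel weight two and central character $\psi$ whose Galois representation $\rho_\Pi$ lifts $\rhob$. If this space is non-zero we say that $\Pi$ \emph{contributes} to $M(U,V)$. In particular $\TT(U,V)$ is then reduced and $\cO$-flat. The representation $\rho_\Pi$ has determinant $\psi\varepsilon$, has Hodge--Tate weights $\{0,1\}$, and satisfies local-global compatibility at all finite places \cite{Car86,Tay89,Kis08}.

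\begin{notation}
Let $S$ be a finite set of places containing the infinite places, the places above $2$, and those at which $D$ or $\rhob$ ramifies. For $v\mid2$ let $R_v$ be the universal lifting ring of $\rhob|_{G_{F_v}}$ with determinant $\psi\varepsilon$. For the other $v\in S$ let $R_v$ be the maximal reduced $\cO$-flat quotient of that ring. Put $\Rloc=\widehat\bigotimes_{v\in S}R_v$ and
$$
d_v=\begin{cases}3+[F_v:\QQ_2]&\text{if }v\mid2,\\3&\text{if }v\nmid2\infty,\\2&\text{if }v\mid\infty,\end{cases}\qquad\text{so that}\qquad\sum_{v\in S}d_v=3|S| .
$$
For $v\nmid2$ the ring $R_v$ is equidimensional of dimension $1+d_v$, and the point defined by any $\rho_\Pi$ lies on a single component. For finite $v$ this follows from \cite[2.1.6]{Gee11a} and \cite[1.3.2]{BLGGT14}. For infinite $v$ it holds because the generic fibre is open in the conjugacy class of $\operatorname{diag}(1,-1)$.

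Given closed subsets $C_v\subset\Spec R_v$ we write $\prod C_v$ for the closed subset of $\Spec\Rloc$ which they cut out. In the special fibre the dimension of a product is the sum of the dimensions. The irreducible components of a product of $\cO$-flat factors are the products of their components \cite[3.3]{BLGHT11}.
\end{notation}

\begin{con}
Let $V$ be a coefficient module, and let $\rho$ be a lift of $\rhob$ representing the deformation over $\TT(U,V)$. Let $z=(z_v)_{v\in S}$ be a tuple of $2\times2$ matrices of variables. The lifts $(1+z_v)\rho|_{G_{F_v}}(1+z_v)^{-1}$ define a homomorphism
$$
\Rloc\to\TT(U,V)[[z]] .
$$
Here we use that $V$ is a quotient of a torsion-free coefficient module, so that $\TT(U,V)$ is a quotient of a reduced $\cO$-flat Hecke algebra. Let $I(V)$ be the intersection of the kernels of these homomorphisms as $U$ runs over \emph{all} levels, and set
$$
Z(V)=\Spec\Rloc/I(V).
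$$
\end{con}

\begin{lem}\label{lem-Z}\hfill
\begin{enumerate}
\item If $0\to V'\to V\to V''\to0$ is exact then $Z(V)=Z(V')\cup Z(V'')$ as sets.
\item $Z(\sigma)$ is non-empty if and only if $\rhob$ is modular for $D$ of weight $\sigma$.
\item If $\lambda=\bigotimes\lambda_v$, with each $\lambda_v$ trivial or a supercuspidal type, then $Z(\lambda)$ maps into $\Spec R_v^{\bt(\lambda_v),\psi}$ for each $v\mid2$.
\end{enumerate}
\end{lem}
\begin{proof}
By exactness, $\TT(U,V')$ and $\TT(U,V'')$ are quotients of $\TT(U,V)$ by two ideals whose product is zero. Hence $I(V')I(V'')\subset I(V)\subset I(V')\cap I(V'')$, giving (1). Part (2) is immediate. Part (3) is local-global compatibility, since $\TT(U,\lambda)[[z]]$ is reduced and $\cO$-flat.
\end{proof}

\section{Non-paritious weights}

In this section we bound $Z(\sigma)$ from above. Fix a Serre weight $\sigma=\bigotimes\sigma_v$ with central character $\overline\psi{}^{-1}$, and lifts $\sigt_v$. These give integers $a_\kappa,b_\kappa$ for each $\kappa:F\to\Qb$, and we put $n_\kappa=a_\kappa-b_\kappa$.

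\begin{con}
The group $(\cO_F\otimes\ZZ_2)^\times$ is the product of a finite group and a free $\ZZ_2$-module. It therefore has a character $\eta$, congruent to $\prod\kappa^{b_\kappa}$ modulo $\varpi$, such that $\eta^2\prod\kappa^{n_\kappa}$ has finite order. Set
$$
L=\bigotimes_\kappa\Sym^{n_\kappa}\cO^2,\qquad V_\sigma=L\otimes(\eta\circ\det),
$$
where $U_2$ acts on the $\kappa$-th factor through $\kappa$. Then $V_\sigma/\varpi=\sigma$, and the central character of $V_\sigma$ has finite order.
\end{con}

\begin{lem}\label{lem-classical}
There is a character $\xi$ of $\Af^\times$ with the following property. Let $W$ be a smooth representation of $U_2$ on a finite free $\cO$-module, with trivial central character, and let $U$ be sufficiently small. Then $H(U,V_\sigma\otimes W)\otimes\Qb$ is a sum of spaces $(\Pi_{\mathrm f}\otimes W)^U$, with $T_w$ and $S_w$ rescaled by $\xi(\pi_w)^{-1}$ and $\xi(\pi_w)^{-2}$ for a uniformiser $\pi_w$ at $w$. The automorphic representations $\Pi$ and their multiplicities do not depend on $W$. Each $\Pi$ corresponds to a non-dihedral Hilbert cusp form of weights $(n_\kappa+2)_\kappa$.
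\end{lem}
\begin{proof}
For $x$ in the group $F_+^\times$ of totally positive elements put $\nu(x)=\prod\kappa(x)^{-n_\kappa/2}$, using $\Qb\cong\mathbb{C}$ to take positive square roots. On the totally positive units $\nu/\eta$ has finite order. By Chevalley's theorem it is trivial on $F_+^\times\cap N$ for some compact open $N\subset\Af^\times$ containing $(\cO_F\otimes\ZZ_2)^\times$. So there is a character $\xi$ of $\Af^\times$ which equals $\nu$ on $F_+^\times$ and equals $x\mapsto\eta(x_2)$ on $N$. Take $U$ with $\Nrd(U)\subset N$, and replace a section $\phi$ by
$$
\phi'(g)=\xi(\Nrd g)\,g_2\,\phi(g),
$$
where the component $g_2$ of $g$ above $2$ acts through $L$ only. Then $U$ acts on $\phi'$ through $W$ only, while an element of $D^\times$ with totally positive norm acts through $\bigotimes_\kappa\Sym^{n_\kappa}\otimes\det^{-n_\kappa/2}$. The latter is a representation of the identity component of $(D\otimes\mathbb{R})^\times$. The decomposition is now the usual description of cohomology by automorphic forms (Matsushima's formula if $i=1$).

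If some $\Pi$ occurring after localisation were one-dimensional or dihedral, then $\tr\rhob$ would vanish on a coset of a subgroup of $G_F$ of index at most two. This is impossible, since such a coset maps onto the projective image $\SL_2(\FF_{2^r})$.
\end{proof}

\begin{prop}\label{prop-upper}
For each $v\mid2$ the set $Z(\sigma)$ maps into $Y(\sigt_v)\subset\Spec R_v$. In particular, if $\rhob$ is modular for $D$ of weight $\sigma$ then $\sigma_v\in\Wcr(\rhob|_{G_{F_v}})$.
\end{prop}
\begin{proof}
Take $U$ sufficiently small, and let $\TT$ be the Hecke algebra acting faithfully on $H(U,V_\sigma)$. By Lemma~\ref{lem-classical} it is reduced and $\cO$-flat. Let $\rho$ be the Galois representation at a $\Qb$-point of $\TT$, and let $\Pi$ be the corresponding automorphic representation, which is unramified above $2$. The adjoint lift of $\Pi$ \cite{GJ78} is a self-dual cuspidal representation of $\GL_3$, unramified above $2$, and it is regular algebraic whatever the parities of the $n_\kappa$. Up to a Tate twist its Galois representation is $\ad^0\rho$, because $T_w^2/S_w$ is unaffected by the rescaling. By \cite[2.1.1]{BLGGT14}, $\ad^0\rho|_{G_{F_v}}$ is therefore crystalline with $\kappa$-Hodge--Tate weights $0,\pm(n_\kappa+1)$.

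By the main theorem of \cite{DM13}, if a tensor product of two non-zero representations is crystalline then each factor is a twist of a crystalline representation. Applying this to $\rho\otimes\rho^\vee$ gives $\rho|_{G_{F_v}}=r\otimes\mu$, with $r$ crystalline and $\mu$ a character. Moving a crystalline character from one factor to the other, we can assume that $r$ has type $\sigt_v$ and that $\mu$ is trivial on a fixed uniformiser. On $\cO_{F_v}^\times$ the character $\varepsilon^{-1}\det\rho$ is the inverse of the central character of $V_\sigma$. Comparing determinants gives
$$
\mu^2=\Big(\eta^{-1}\prod_\kappa\kappa^{b_\kappa}\Big)^2\qquad\text{on }\cO_{F_v}^\times .
$$
Thus $\mu$ lies in a finite set which does not depend on $U$ or $\rho$, and we can assume that it takes values in $\cO^\times$. Moreover $\overline\mu^2=1$, and so $\overline\mu=1$.

For each $\mu$ in this set let $J_\mu$ be the kernel of the map $R_v^\square\to R_v^{\sigt_v}$ classifying the twist by $\mu$ of the universal lift. We have shown that $J=\bigcap_\mu J_\mu$ maps to zero in $\TT[[z]]$. Every $\TT(U',\sigma)$ is a quotient of such a $\TT$, so $I(\sigma)$ contains the image of $J+(\varpi)$. Since $\mu\equiv1$ modulo $\varpi$, each $J_\mu+(\varpi)$ is the ideal defining $R_v^{\sigt_v}/\varpi$. Hence $J+(\varpi)$ cuts out $Y(\sigt_v)$ in $\Spec R_v$.
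\end{proof}

\begin{prop}\label{prop-oldforms}
Suppose that $\rhob$ is modular for $D$ of weight $\sigma$, and that $\sigma_v$ is one-dimensional for some $v\mid2$. Then $\rhob$ is also modular for $D$ of the weight obtained by tensoring $\sigma_v$ with the Steinberg representation.
\end{prop}
\begin{proof}
As $H(U,V_\sigma)\neq0$ for $U$ small, some $\Pi$ in Lemma~\ref{lem-classical} has $\Pi_{\mathrm f}^U\neq0$. Then $\Pi_v$ is an irreducible unramified principal series, so it contains the characteristic zero Steinberg representation of $\GL_2(k_v)$. Taking $W$ to be a lattice in this self-dual representation gives $H(U,V_\sigma\otimes W)\neq0$. Now reduce modulo $\varpi$.
\end{proof}

\section{Patching}

We now bound $Z(V)$ from below. At the prime $2$ the Taylor--Wiles primes cannot kill the whole dual Selmer group. Following \cite{KW09b}, we make up for this by twisting with characters ramified at those primes. The next lemma is a version of \cite[Lemma 5.10]{KW09b}, and we give the proof to make clear that it holds for every $F$. Write $\ad$ for the adjoint representation of $\rhob$ on $2\times2$ matrices.

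\begin{lem}\label{lem-primes}
Fix $h\geq\max(|S|,\dim H^1(G_{F,S},\ad))$ and put $m=h+2-|S|$. For all large $n$ there is a set $Q$ of $h$ places outside $S$ such that:
\begin{enumerate}
\item for $w\in Q$ we have $q_w\equiv1$ modulo $2^n$, and $\rhob(\Frob_w)$ has distinct eigenvalues;
\item the kernel of $H^1(G_{F,S},\ad)\to\bigoplus_{w\in Q}H^1(G_{F_w},\ad)$ has dimension at most $2$;
\item there is a surjection $\chi_n:G_F\to(\ZZ/2^n)^m$ which is unramified outside $Q$ and trivial on $G_{F_v}$ for all $v\in S$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\zeta$ be a $2$-power root of unity of maximal order subject to $\zeta+\zeta^{-1}\in F$, and put $u_0=2+\zeta+\zeta^{-1}$. This is a totally positive $S$-unit. It is not a square in $F$, but it is a square in $F(\zeta_{2^{n+1}})$ for $n$ large. Set
$$
F_n=F(\zeta_{2^{n+1}},u_0^{1/2^n}),\qquad\Gamma=\Gal(F_n/F)\subset\ZZ/2^n\rtimes(\ZZ/2^{n+1})^\times,
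$$
where the embedding is defined using a real root of $u_0$. The subgroup fixing $\zeta_{2^{n+1}}$ consists of even translations. On the other hand $\Gamma$ contains complex conjugation $(0,-1)$ and an element $(a,*)$ with $a$ odd, and their commutator generates all the even translations. So $\Gamma^{\mathrm{ab}}$ embeds in $(\ZZ/2^{n+1})^\times$, and $\dim\Hom(\Gamma,\FF)\leq2$.

Let $E/F$ be the extension cut out by $\ad$, with group $G=\SL_2(\FF_{2^r})$. As $G$ is simple and $\Gamma$ is a $2$-group, $\Gal(EF_n/F)=G\times\Gamma$. We have $H^1(G,\ad)=0$ by \cite[Lemma 42]{Dic01}, so $H^1(G\times\Gamma,\ad)=\Hom(\Gamma,\FF)$. Let $c\in H^1(G_{F,S},\ad)$ lie outside this subspace, so that $c$ restricts to a non-zero homomorphism on $G_{EF_n}$. If $g\in G$ has distinct eigenvalues then $(g-1)\ad$ is the orthogonal complement of the centraliser of $g$ under the trace pairing. These centralisers span $\ad$, so we can choose $g$ with $c(G_{EF_n})\not\subset(g-1)\ad$. Then some $\gamma\in G_{F_n}$ lifting $g$ has $c(\gamma)\notin(g-1)\ad$. By Chebotarev there are infinitely many $w$ which split in $F_n$, at which $\rhob(\Frob_w)$ has distinct eigenvalues, and at which $c$ is non-zero. Choosing such places one at a time, and adding more if necessary, we obtain (1) and (2) with every $w\in Q$ split in $F_n$.

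By class field theory, the Galois group of the maximal abelian extension of $F$ which is split at $S$, tame at $Q$ and unramified elsewhere contains the cokernel of $\cO_{F,S}^\times\to\prod_{w\in Q}k_w^\times$. The group $\cO_{F,S}^\times\otimes\FF_2$ has dimension $|S|$, and $-1$ and $u_0$ are independent in it. Both are $2^n$-th powers in each $k_w$. So the image of $\cO_{F,S}^\times$ in $\prod k_w^\times\otimes\ZZ/2^n\cong(\ZZ/2^n)^h$ is generated by $|S|-2$ elements, and the cokernel surjects onto $(\ZZ/2^n)^m$. A subquotient of a finite abelian group is isomorphic to a quotient of it, and this gives (3).
\end{proof}

Let $R_S$ be the universal ring for deformations of $\rhob$ which are unramified outside $S$, have determinant $\psi\varepsilon$, and are classified by $R_v$ at each $v\in S$. Choosing a lift representing the universal deformation makes $R_S$ an $\Rloc$-algebra.

\begin{prop}\label{prop-patch}
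Let $V$ be a coefficient module which is free over $A$, where $A=\cO$ or $A=\FF$. Let $U$ be a level which is maximal outside $S$, and suppose that $M(U,V)\neq0$. Then there are a ring $R_\infty=\Rloc[[x_1,\ldots,x_N]]$, a surjection of $\Rloc$-algebras $R_\infty\to R_S$ and a finite $R_\infty$-module $M_\infty$ such that:
\begin{enumerate}
\item $I(V)$ kills $M_\infty$, and $I(V/\varpi)$ kills $M_\infty/\varpi$;
\item $M_\infty$ is Cohen--Macaulay of dimension $\dim A+3|S|+N$;
\item $M(U,V)$ is a quotient of $M_\infty$;
\item $M_\infty\otimes_{R_\infty}R_S$ is finite over $\cO$.
\end{enumerate}
In particular $\dim Z(V)\geq\dim A+3|S|$.
\end{prop}
\begin{proof}
Take $h$, $m$, $Q$ and $\chi_n$ from Lemma~\ref{lem-primes}, and put $N=2h+1$ and $j=4|S|-1$.

\emph{The rings.} Let $R_Q$ classify deformations which are unramified outside $S\cup Q$ and are classified by $R_v$ at each $v\in S$. We do not fix the global determinant. Adding frames at the places in $S$ gives an $\Rloc$-algebra $R_Q^\square\cong R_Q[[z_1,\ldots,z_j]]$. We choose this isomorphism so that the surjection $R_Q^\square\to R_S$ killing the $z_l$ is $\Rloc$-linear.

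Let $\mathcal{L}$ be the Selmer structure on $\ad$ which is zero at $S$, unrestricted at $Q$ and unramified elsewhere. We have $\ad^\vee(1)\cong\ad$, and $h^1(G_{F_w},\ad)-h^0(G_{F_w},\ad)=2$ for $w\in Q$. By the Greenberg--Wiles formula, the relative tangent space of $R_Q^\square$ over $\Rloc$ has dimension
$$
h^1_{\mathcal{L}}+\sum_{v\in S}h^0(G_{F_v},\ad)-1=h^1_{\mathcal{L}^\perp}+2h-1 .
$$
This is at most $N$ by Lemma~\ref{lem-primes}(2), so we can choose a surjection $R_\infty\to R_Q^\square$.

\emph{The modules.} Let $U_0(Q)\subset U$ be the level which is Iwahori at $Q$. Let $U_Q$ be the kernel of the map $U_0(Q)\to\Delta=\prod_{w\in Q}k_w^\times\otimes\ZZ/2^n$ given by the ratios of the diagonal entries. The group $\Delta$ acts freely on $X_{U_Q}/\Af^\times$, and localised cohomology is concentrated in one degree. So by Hochschild--Serre $M(U_Q,V)$ is cohomologically trivial, hence free over $A[\Delta]$, with invariants and coinvariants $M(U_0(Q),V)$. Choose an eigenvalue of $\rhob(\Frob_w)$ for each $w\in Q$, and let $M_Q$ be the summand of $M(U_Q,V)$ on which the Iwahori Hecke operator at $w$ has this residual eigenvalue. As usual (see \cite[\S7]{KW09b}), the distinctness of the eigenvalues implies the following. The coinvariants of $M_Q$ are isomorphic to $M(U,V)$. Every deformation of $\rhob|_{G_{F_w}}$ is a sum of two characters. On $M_Q$, one of these characters gives the action of $\Delta$ when restricted to inertia, and the other gives its inverse.

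Put $\Delta'=(\ZZ/2^n)^m$. The twist by $\chi_n$ of the deformation over $\TT(U_Q,V)$ defines a map $R_Q\to\TT(U_Q,V)[\Delta']$, and so $R_Q^\square$ acts on
$$
M_n=M_Q[\Delta'][[z_1,\ldots,z_j]] .
$$
This module is free over $\Lambda_n=A[\Delta\times\Delta'][[z_1,\ldots,z_j]]$, and its quotient by the augmentation ideal is $M(U,V)$. Since $\chi_n$ is trivial at $S$, the ideal $I(V)$ kills $M_n$ and the ideal $I(V/\varpi)$ kills $M_n/\varpi$.

View $\Lambda_n$ as a quotient of $\Lambda=A[[\ZZ_2^{h+m}]][[z_1,\ldots,z_j]]$. Let $y_1,\ldots,y_{h+m+j}\in\Lambda$ be the elements $\delta^2-1$, for $\delta$ in a basis of $\ZZ_2^{h+m}$, together with the $z_l$. We claim that each $y_l$ acts on $M_n$ as an element $\widetilde y_l\in R_\infty$ which maps to zero in $R_S$. This is clear for the $z_l$. The squares in $\Delta'$ act as values of the universal determinant divided by $\psi\varepsilon$. The squares in $\Delta$ act as products of values on inertia of the ratios of the two characters at the places of $Q$. All these values map to $1$ in $R_S$, which proves the claim.

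\emph{The limit.} Choose a basis of $M_n$ lifting a fixed basis of $M(U,V)$. Modulo any fixed power of the maximal ideals of $\Lambda$, $R_S$ and $R_\infty$, there are only finitely many possibilities for the action of $R_\infty$ on $M_n$, the map $R_\infty\to R_S$ and the elements $\widetilde y_l$. We can therefore pass to a sequence of $n$ along which these data converge. The limit is a finite free $\Lambda$-module $M_\infty$ with a commuting action of $R_\infty$, and it satisfies (1) and (3). Each $y_l$ still acts as an element of the kernel of $R_\infty\to R_S$. Since $\Lambda$ is finite free over $A[[y_1,\ldots,y_{h+m+j}]]$, it follows that $M_\infty$ is finite over $R_\infty$, satisfies (4), and is Cohen--Macaulay of dimension
$$
\dim A+h+m+j=\dim A+3|S|+2h+1 .
$$
This is (2). The last assertion follows from (1) and (2).
\end{proof}

\section{Modular points on prescribed components}

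Let $\lambda=\bigotimes_{v\mid2}\lambda_v$, with each $\lambda_v$ trivial or a supercuspidal type. By a \emph{component of type $\lambda$} we mean a product $C=\prod_{v\in S}C_v$, where $C_v$ is an irreducible component of $\Spec R_v^{\bt(\lambda_v),\psi}$ for $v\mid2$, and of $\Spec R_v$ for $v\nmid2$. It has dimension $1+3|S|$. Let $R_C$ be the quotient of $R_S$ cut out by $C$. The $C_v$ are stable under conjugation \cite[1.2.2]{BLGGT14}, so $R_C$ classifies the deformations which lie locally on the $C_v$.

\begin{lem}\label{lem-support}
Suppose that $\Pi$ contributes to $M(U,\lambda)$, with $U$ maximal outside $S$. Then $\rho_\Pi$ lies on a unique component $C$ of type $\lambda$. The special fibre of $C$ is contained in $Z(\lambda/\varpi)$, and $R_C$ is finite over $\cO$.
\end{lem}
\begin{proof}
Uniqueness follows from Lemma~\ref{lem-local}(4) at $v\mid2$, and was recalled in Section~\ref{sec-forms} at the other places. Apply Proposition~\ref{prop-patch} with $V=\lambda$. By Lemma~\ref{lem-Z}(3) the support of $M_\infty$ lies over the union of the components of type $\lambda$. As $M_\infty$ is Cohen--Macaulay of dimension $1+3|S|+N$, its support is a union of full preimages in $\Spec R_\infty$ of such components. It contains the point given by $\rho_\Pi$, and so it contains the preimage of $C$. The remaining assertions now follow from parts (1) and (4) of the proposition.
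\end{proof}

\begin{thm}[Kisin]\label{thm-kisin}\hfill
\begin{enumerate}
\item Let $K/\QQ_2$ be finite and let $\rb:G_K\to\GL_2(\FF)$ be trivial. Then all the non-ordinary Barsotti--Tate lifts of $\rb$ lie on one irreducible component of the Barsotti--Tate lifting ring.
\item Let $\rho:G_F\to\GL_2(\cO)$ be unramified almost everywhere, with $\varepsilon^{-1}\det\rho$ totally even of finite order. Suppose that its reduction is modular with non-solvable image, and that at each $v\mid2$ it is potentially Barsotti--Tate and not potentially ordinary. Then $\rho$ is modular.
\end{enumerate}
\end{thm}
\begin{proof}
For (1) see \cite[\S2.3]{Kis09b} or \cite[Theorem 1.1]{Kim11}. Part (2) is contained in \cite[Theorem 0.9]{Kis09b}.
\end{proof}

\begin{prop}\label{prop-components}
Let $\lambda_0$ and $\lambda$ be products of supercuspidal types, and suppose that $\Pi_0$ contributes to $M(U,\lambda_0)$, with $U$ maximal outside $S$. Let $C$ be a component of type $\lambda$ such that $\rho_{\Pi_0}$ lies on $C_v$ for every $v\in S$ not dividing $2$. Then the special fibre of $C$ is contained in $Z(\lambda/\varpi)$.
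\end{prop}
\begin{proof}
We first show that $R_C$ is finite over $\cO$. For $v\mid2$ choose a finite extension $K_v/F_v$ over which $\rhob$ and the inertial types of $\lambda_v$ and $\lambda_{0,v}$ become trivial. Over $K_v$, both $\rho_{\Pi_0}$ and the characteristic zero points of $C_v$ are Barsotti--Tate and non-ordinary. By Theorem~\ref{thm-kisin}(1) and \eqref{eq-twist}, such lifts with determinant $\psi\varepsilon$ lie on at most two components of the fixed determinant ring, and these are exchanged by the unramified quadratic twist. They therefore have the same image under restriction to the unramified quadratic extension $K_v'$ of $K_v$.

Choose a solvable totally real Galois extension $F'/F$ whose completions above each $v\mid2$ contain $K_v'$. Its degree is even, and $\rhob|_{G_{F'}}$ has non-solvable image. The base change of $\Pi_0$ to $F'$ is unramified above $2$, and it transfers to the totally definite quaternion algebra which is split at all finite places. Apply Lemma~\ref{lem-support} over $F'$, with trivial coefficients and with the set of places above $S$. We find that $\rho_{\Pi_0}|_{G_{F'}}$ lies on a unique component $C'$, and that $R_{C'}$ is finite over $\cO$. For each place $w$ above $v\in S$, restriction to $G_{F'_w}$ carries $C_v$ and the point $\rho_{\Pi_0}$ into one irreducible set. For $v\mid2$ we have just seen this, and for the other $v$ it holds by hypothesis. So $C_v$ is carried into $C'_w$, and restriction defines a map $R_{C'}\to R_C$. This map is finite by \cite[1.2.3]{BLGGT14}, and hence $R_C$ is finite over $\cO$.

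Next, the version of $R_C$ framed at $S$ has a presentation over the ring of functions on $C$ with $n+|S|-1$ generators and $n$ relations, for some $n$. See \cite[4.1.5]{Kis07} and \cite[\S4]{KW09b}; the hypothesis needed at the prime $2$ is that $\ad$ modulo scalars has no invariants, and this holds because the image of $\rhob$ is non-solvable. Therefore
$$
\dim R_C\geq(1+3|S|)+(|S|-1)-(4|S|-1)=1 .
$$
It follows that $R_C$ has a point in characteristic zero. By Theorem~\ref{thm-kisin}(2) this point is $\rho_\Pi$ for a cuspidal representation $\Pi$ of $\GL_2$ over $F$. It has parallel weight two and central character $\psi$, and it is unramified outside $S$.

Let $v$ be a finite place at which $D$ ramifies. Then $\rho_\Pi$ and $\rho_{\Pi_0}$ are smooth points on the same component $C_v$, so their restrictions to inertia at $v$, including the monodromy, are isomorphic \cite[1.3.4]{BLGGT14}. Hence $\Pi_v$ lies in the discrete series, and $\Pi$ transfers to $D$. By local-global compatibility above $2$, it contributes to $M(U',\lambda)$ for some $U'$ which is maximal outside $S$. Lemma~\ref{lem-support} finishes the proof.
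\end{proof}

\section{Proof of the main theorem}

We keep the notation of Section~\ref{sec-forms}. The last ingredient is a local statement, which we prove with a second global representation. Its image is made non-solvable by the good dihedral primes of \cite{KW09a}.

\begin{prop}\label{prop-transport}
Let $\lambda=\bigotimes\lambda_v$ be a product of supercuspidal types, and let $\sigma=\bigotimes\sigma_v$ be a constituent of $\lambda/\varpi$. If $\sigma_v$ is not Steinberg then $\cZ(\sigt_v)\subset\cZ(\bt(\lambda_v))$.
\end{prop}
\begin{proof}
Let $D_1$ be a totally definite quaternion algebra over $F$ which is split above $2$. Choose a level $U$ for $D_1$ and a set $S$ as in Section~\ref{sec-forms}, outside which $U$ is maximal. Let $E$ be the compositum of the quadratic extensions of $F$ unramified outside $S$, and let $\ell$ be an odd prime unramified in $E/\QQ$. By Chebotarev there is a place $w\notin S$ which splits in $E$ and has $q_w\equiv-1$ modulo $\ell$. Let $\theta$ be a character of order $\ell$ of the multiplicative group of the quadratic extension of $k_w$. Let $\Theta$ be a lattice in the associated cuspidal representation of $\GL_2(k_w)$, which has trivial central character.

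For a coefficient module $V$ let $\mathcal{S}(V)$ be the space of functions
$$
\phi:D_1^\times\backslash(D_1\otimes\Af)^\times\to V\otimes\Theta,\qquad\phi(guz)=\psi(z)u^{-1}\phi(g)\quad(u\in U,\ z\in\Af^\times).
$$
By our condition on levels, $\mathcal{S}(V)$ is a non-empty finite sum of copies of $V\otimes\Theta$. Thus $\mathcal{S}$ is exact and $\mathcal{S}(\sigma)\neq0$. A system of Hecke eigenvalues in $\mathcal{S}(\sigma)$ lifts to one in $\mathcal{S}(\lambda)\otimes\Qb$, and so it comes from an automorphic representation $\Pi_1$ which is supercuspidal of depth zero at $w$. Let $\rhob_1$ be the reduction of $\rho_{\Pi_1}$. It has determinant $\overline\psi$, and it is modular for $D_1$ of weight $\sigma$, at a level which is maximal outside $S_1=S\cup\{w\}$.

Inertia at $w$ acts on $\rhob_1$ through two distinct characters of order $\ell$ which are exchanged by Frobenius. So $\rhob_1|_{G_{F_w}}$ is irreducible. If the image of $\rhob_1$ were solvable then, by Dickson's classification in characteristic $2$, $\rhob_1$ would be induced from a quadratic extension of $F$. This extension would be unramified outside $S$, because $\ell$ is odd. Then $w$ would split in it and $\rhob_1|_{G_{F_w}}$ would be reducible. Hence the image is non-solvable.

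We now apply the previous sections to $(D_1,\rhob_1,S_1)$. Proposition~\ref{prop-patch} gives $\dim Z(\sigma)\geq3|S_1|$. On the other hand $Z(\sigma)$ lies in the special fibre, and by Proposition~\ref{prop-upper} and Lemma~\ref{lem-Z} it maps into $Y(\sigt_v)\cap Y(\bt(\lambda_v))$ for every $v\mid2$. So it is contained in a product whose factor at each $v\in S_1$ has dimension at most $d_v$. Since $\sum d_v=3|S_1|$, each of these intersections has dimension exactly $d_v$. By Lemma~\ref{lem-local}(3), $\cZ(\sigt_v)$ and $\cZ(\bt(\lambda_v))$ have a common component. If $\sigma_v$ is not Steinberg then $\cZ(\sigt_v)$ is irreducible by Proposition~\ref{prop-loci}, and the inclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
One implication is Proposition~\ref{prop-upper}. For the other, write $\rhob_v=\rhob|_{G_{F_v}}$ and suppose that $\sigma_v\in\Wcr(\rhob_v)$ for all $v\mid2$. Then $\sigma$ has central character $\overline\psi{}^{-1}$. Let $P$ be the set of $v\mid2$ for which $\rhob_v$ is not tr\`es ramifi\'e. If $v\in P$ and $\sigma_v$ is Steinberg then, by Propositions~\ref{prop-steinberg}(2) and~\ref{prop-oldforms}, we can replace $\sigma_v$ with $\sigma_v^\flat$. So we assume that $\sigma_v$ is not Steinberg for any $v\in P$.

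Let $\lambda_0$ be the product of the types in Lemma~\ref{lem-types}(1). Since $\rhob$ is modular for $D$ of some weight, and that weight is a constituent of $\lambda_0/\varpi$, some $\Pi_0$ contributes to some $M(U,\lambda_0)$. Choose $S$ so that $U$ is maximal outside $S$. For $v\in P$ let $\lambda_v$ be a type attached to $\sigma_v$ by Lemma~\ref{lem-types}(2), and for the other $v\mid2$ let $\lambda_v=\lambda_{0,v}$. Then $\sigma$ is a constituent of $\lambda/\varpi$.

We choose a component $C$ of type $\lambda$, together with closed subsets $B_v$ of the special fibres of the $C_v$, as follows.
\begin{itemize}
\item For $v\in P$ let $B_v$ be an irreducible component of $Y(\sigt_v)$, which is non-empty because $\sigma_v\in\Wcr(\rhob_v)$. By Proposition~\ref{prop-transport} and Lemma~\ref{lem-local}, $B_v$ lies in the special fibre of $\Spec R_v^{\bt(\lambda_v),\psi}$. Let $C_v$ be a component containing it.
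\item For $v\in S\setminus P$ let $C_v$ be the component containing $\rho_{\Pi_0}$, and let $B_v$ be its special fibre.
\end{itemize}
Each $B_v$ has dimension $d_v$, so $B=\prod B_v$ has dimension $3|S|$. By Proposition~\ref{prop-components} and Lemma~\ref{lem-Z}(1),
$$
B\subset Z(\lambda/\varpi)=\bigcup_{\sigma'}Z(\sigma'),
$$
where $\sigma'$ runs over the constituents of $\lambda/\varpi$. Choose $\sigma'$ so that $B\cap Z(\sigma')$ has dimension $3|S|$. Then $\rhob$ is modular for $D$ of weight $\sigma'$, and it remains to show that $\sigma'=\sigma$.

Suppose that $v\in P$. Proposition~\ref{prop-upper} shows that $B_v\cap Y(\sigt'_v)$ has dimension $d_v$. So $\cZ(\sigt_v)$ and $\cZ(\sigt'_v)$ have a common component by Lemma~\ref{lem-local}(3). By the choice of $\lambda_v$ the weight $\sigma'_v$ is not Steinberg, and so Proposition~\ref{prop-loci} gives $\sigma'_v=\sigma_v$. Finally, suppose that $v\mid2$ and $\rhob_v$ is tr\`es ramifi\'e. Both $\sigma_v$ and $\sigma'_v$ lie in $\Wcr(\rhob_v)$, the latter by Proposition~\ref{prop-upper}. By Proposition~\ref{prop-steinberg}(1) both are Steinberg, and so they are equal.
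\end{proof}

\end{document}
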